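\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}\newcommand{\F}{\mathbb{F}}\newcommand{\cp}{\mathbb{CP}^3}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\SU}{\mathrm{SU}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\qi}{\mathbf{i}}\newcommand{\qj}{\mathbf{j}}\newcommand{\qk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}\newcommand{\cK}{\mathcal{K}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cV}{\mathcal{V}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\title{Embedded Hyperbolic Special Lagrangians in nearly K\"ahler $\cp$, the Flag Manifold and $S^6$}
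\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove a gluing theorem for special Lagrangians in nearly K\"ahler six-manifolds with a circle symmetry. It joins many translates of one Lagrangian along a link. We use it to show that $\cp$, the flag manifold $\F_{1,2}(\C^3)$ and $S^6$ each contain infinitely many pairwise incommensurable closed hyperbolic three-manifolds as embedded special Lagrangians. In particular, the link of an isolated coassociative singularity in $\R^7$ can be hyperbolic.
\end{abstract}

The cone over a Lagrangian submanifold of a nearly K\"ahler six-manifold $M$ is coassociative in the $G_2$-cone over $M$. Compact embedded Lagrangians are therefore links of coassociative cones with an isolated singularity, and one would like to know which three-manifolds occur. These Lagrangians are automatically special, and their deformation problem is elliptic of index zero, so examples are hard to come by.

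In $\cp$, Aslan \cite{Asl} showed that the Lagrangians with a three-dimensional symmetry group are homogeneous and listed them. Liefsoens and Van der Veken \cite{LV} classified all homogeneous ones. The other known compact examples are the circle bundles over superminimal surfaces of Storm and Konstantinov \cite{Sto2,Kon}. The situation in the flag manifold $\F$ is similar \cite{Sto1}, and the large families known in $S^6$ are ruled by circles \cite{Lot2}. To our knowledge, every compact example in the literature on these three spaces is Seifert fibred. For the \emph{K\"ahler} forms of $\cp$ and $\F$ there is a genuine restriction: by a theorem of Viterbo and Eliashberg, no closed embedded Lagrangian carries a metric of negative curvature \cite[Section 1.7]{EGH}.

We show that this restriction fails for the nearly K\"ahler forms. The main result is Theorem \ref{thm:main}: \emph{each of $\cp$, $\F$ and $S^6$ contains infinitely many compact embedded special Lagrangians that are diffeomorphic to pairwise incommensurable hyperbolic manifolds.} They have no continuous symmetry and are not foliated by circles. Those in $S^6$ give area-minimising cones in $\R^7$ with an isolated singularity and a hyperbolic link.

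The usual connected sum of special Lagrangians is not available here. The form $3\re\psi=d\omega$ integrates to zero over every three-chain with boundary on a Lagrangian, whereas it does not on the disc spanning a Lawlor neck. We glue along curves instead. In Section \ref{sec:glue} we take $N$ translates of a Lagrangian $Y$ under a circle action and attach them, like the sheets of a helicoid, to the boundary of a circle-invariant Lagrangian $W$. Theorem \ref{thm:glue} corrects the result to an embedded Lagrangian, in any compact nearly K\"ahler manifold. In Section \ref{sec:link} we arrange that $W$ consists of solid tori meeting $Y\cong S^3$ in a hyperbolic link. Section \ref{sec:blocks} constructs $Y$ and $W$. In $\cp$ they come from the Berger sphere and the $S^1\times S^2$ of \cite{Asl}.

Several ideas are borrowed. Gluing with a large cyclic symmetry follows the approach of Kapouleas to minimal surfaces, which was applied to special Lagrangian cones in $\C^3$ in \cite{HK}; see also \cite{HPO} for embedded links in $S^5$. Our linear estimate uses Simon's scaling method \cite{Sim}. The auxiliary function that makes the equation elliptic is suggested by the associative deformation problem in the sine cone \cite{Kaw}. The spectral computation for the Lawson--Osserman link goes back to \cite{Lot3}, torus-invariant coassociative cones appear in \cite{Lot1}, and links of great circles were studied by Walsh \cite{Wal}.

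\section{Background}
Throughout, $(M,g,J,\omega,\psi)$ is a compact nearly K\"ahler six-manifold, with $\omega=g(J\cdot,\cdot)$, $d\omega=3\re\psi$ and $d\im\psi=-2\omega\wedge\omega$. An automorphism is an isometry that preserves $J$, and hence $\psi$. We call a three-plane \emph{special} if $\omega$ and $\re\psi$ vanish on it, and orient it by $\im\psi$. The tangent planes of a Lagrangian are special. For any vector $V$ and any special plane $\Pi$,
\begin{equation}\label{eq:star}
(\iota_V\re\psi)|_\Pi=*\,(\iota_V\omega)|_\Pi .
\end{equation}
Indeed, both sides vanish for $V\in\Pi$, and the case $V\in J\Pi$ holds because $\psi$ has type $(3,0)$. So a variation $V$ of a Lagrangian $L$ is Lagrangian to first order if and only if $\eta=\iota_V\omega|_L$ satisfies $*d\eta=-3\eta$. We call such an $\eta$ a \emph{Jacobi form}. Infinitesimal automorphisms give examples.

On an oriented Riemannian three-manifold, consider pairs $\xi=(\eta,f)$ of a one-form and a function, and put
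\[D\xi=(*d\eta+3\eta+df,\ d^*\eta-f),\qquad D_0\xi=(*d\eta+df,\ d^*\eta).\]
Both operators are elliptic and self-adjoint, and $D_0^2$ is the Hodge Laplacian. Applying $d^*$ to the first component shows that
\begin{equation}\label{eq:f}
D\xi=0\quad\Longrightarrow\quad d^*df+3f=0 .
\end{equation}
Thus on a closed manifold the kernel of $D$ consists of the pairs $(\eta,0)$ with $\eta$ a Jacobi form.

\subsection{Jacobi Forms on Berger Spheres}
On $\Sp(1)$ write $\bar b\,db=b_1\qi+b_2\qj+b_3\qk$ and $b_{23}=b_2\wedge b_3$, so that $db_1=-2b_{23}$ and cyclically. Let $e_1,e_2,e_3$ be the dual fields. Take the metric in which they are orthogonal with $|e_1|=A_1$ and $|e_2|=|e_3|=A_2$. Then $\eta=\sum\eta_lb_l$ is a Jacobi form if and only if
\begin{equation}\label{eq:berger}
\sum d\eta_l\wedge b_l+\kappa\,\eta_1b_{23}+(\mu-2)(\eta_2b_{31}+\eta_3b_{12})=0,
\qquad(\kappa+2,\mu)=\pm3(A_2^2/A_1,\,A_1),
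\end{equation}
where the sign depends on the orientation. With $\partial=e_2-ie_3$ and $\eta_\pm=\eta_2\mp i\eta_3$ this reads
\begin{equation}\label{eq:system}
\partial\eta_--\bar\partial\eta_++2i\kappa\eta_1=0,\qquad
(e_1+i(\mu-2))\eta_+=\partial\eta_1,\qquad (e_1-i(\mu-2))\eta_-=\bar\partial\eta_1 .
\end{equation}
Functions decompose into components of degree $k$ and weight $m$, with $|m|\le k$ and $m\equiv k \bmod 2$. On such a component $e_1=im$, and
\[\partial\bar\partial=m(m-2)-k(k+2),\qquad\bar\partial\partial=m(m+2)-k(k+2).\]
The operator $\partial$ raises the weight by two. So \eqref{eq:system} splits into systems in which $\eta_1$ and $\eta_\pm$ have weights $m$ and $m\pm2$. If $m\ne\pm\mu$, then $\eta_1$ determines $\eta_\pm$, and a non-zero solution requires
\begin{equation}\label{eq:disp}
\mu\big(k(k+2)-m^2\big)+2m^2=\kappa(\mu^2-m^2).
\end{equation}
We call $\eta$ \emph{even} if it is invariant under $-1$, that is, if only even degrees occur.

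\begin{lma}\label{lma:berger}
If $(\kappa,\mu)$ is $(2,2)$ or $(10,2)$, the even Jacobi forms are spanned by $b_2$ and $b_3$. If $(\kappa,\mu)=(0,3)$, they are spanned by $b_1$.
\end{lma}
\begin{proof}
In the last case \eqref{eq:disp} is $3k(k+2)=m^2$, so $k=0$. For $\mu=2$ it is $2k(k+2)=\kappa(4-m^2)$. This has no solution with $m=0$ or $|m|\ge4$. If $m=2$, the third equation of \eqref{eq:system} gives $\bar\partial\eta_1=0$, so $\eta_1=0$. Then $\eta_+=0$ and $\partial\eta_-=0$. As $\eta_-$ has weight zero, it is constant. The case $m=-2$ is conjugate.
\end{proof}

\section{A Gluing Theorem for Special Lagrangians}\label{sec:glue}
Let $G$ be a compact group of automorphisms of $M$ whose identity component is a circle $S^1=\{e^{\theta X}\mid\theta\in\R/2\pi\Z\}$.

\begin{dfn}
Let $Y\subset M$ be a compact, simply connected, embedded Lagrangian. Let $H$ be its stabiliser in $G$ and put $A=H\cap S^1$. Let $W$ be a compact, embedded, $G$-invariant Lagrangian with non-empty boundary. We call $(Y,W)$ a \emph{configuration} if
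\begin{itemize}
\item[(C1)] $G=S^1H$, the circle acts freely on $S^1Y\cup W$, and $(S^1\times Y)/A\to M$ is an embedding;
\item[(C2)] $W\cap S^1Y=\partial W$.
\end{itemize}
Then $\Gamma=W\cap Y$ is a link and $\partial W=S^1\Gamma$. Let $e$ be a unit tangent field of $\Gamma$, extended to $\partial W$ by the circle action. The configuration is \emph{non-degenerate} if
\begin{itemize}
\item[(N1)] every $H$-invariant Jacobi form on $Y$ is zero;
\item[(N2)] every continuous $G$-invariant one-form $\eta$ on $W$ that is a Jacobi form in the interior and has $\eta(e)=0$ on $\partial W$ is zero.
\end{itemize}
\end{dfn}

\begin{thm}\label{thm:glue}
Let $(Y,W)$ be a non-degenerate configuration. For all large $N$ in a certain residue class modulo $|A|$, there is a compact embedded special Lagrangian $L_N\subset M$ on which $\Z_N\subset S^1$ acts freely. The quotient $L_N/\Z_N$ is obtained by attaching $W/\Z_N$ to the exterior of $\Gamma/A$ in $Y/A$.

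The attaching map sends $e^{\theta X}y$, for $y\in\Gamma$, to the point over $y$ with $\arg P=N\theta$. Here $P\colon Y\to\C$ is a defining function of $\Gamma$ that does not depend on $N$.
\end{thm}

The proof takes up this section. We put $\eps=1/N$. Constants $C$ and $c$ do not depend on $N$.

\subsection{The Linear Model}\label{sec:model}
Let $e\in\C^3$ be a unit vector. On $\langle e,Je\rangle^\perp$ the forms $\omega$, $\iota_e\re\psi$ and $\iota_e\im\psi$ are a hyperk\"ahler triple. Let $I$ be the complex structure with K\"ahler form $\iota_e\im\psi$. A three-plane containing $e$ is special if and only if it is the sum of $\R e$ and an $I$-complex line. Reversing $e$ reverses $I$.

Choose linear coordinates $(s,z,w)$ on $(Je)^\perp$ such that $\partial_s=e$ and such that $z=x+i\theta$ and $w$ are $I$-complex coordinates on $(Je)^\perp/\R e$. They need not be orthogonal. Then
\[\hat L=\{w=e^z\}\]
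is special Lagrangian. It is the Riemannian product of $\R e$ and a complex curve, and it is periodic under $z\mapsto z+2\pi i$. Each $v=(v',v_6)\in e^\perp\oplus\R$ gives a solution $\xi_v=(\iota_{v'}\omega|_{\hat L},v_6)$ of $D_0\xi=0$. These are the pairs
\[\big(c_0e^\flat+\re(c_1dz+c_2dw),\ v_6\big),\qquad c_0,v_6\in\R,\quad c_1,c_2\in\C.\]

\begin{lma}\label{lma:liouville}
Every periodic solution of $D_0\xi=0$ on $\hat L$ with $|\xi|\le C(1+|s|+|x|+|w|)^{1/2}$ is one of the $\xi_v$.
\end{lma}
\begin{proof}
Work on the quotient by the period, which has cubic volume growth. Since $D_0^2$ is $-\partial_s^2$ plus the Laplacian of the curve, $\|\partial_s\zeta\|_{L^2}\le\|D_0\zeta\|_{L^2}$ for compactly supported $\zeta$. With a cut-off, every solution therefore satisfies
\[\int_{B_R}|\partial_s\xi|^2\le CR^{-2}\int_{B_{2R}}|\xi|^2 .\]
The $s$-derivatives of $\xi$ are solutions too, so $\int_{B_R}|\partial_s^3\xi|^2\le CR^{-6}R^4\to0$. Hence $\xi$ is polynomial in $s$, and by the growth bound it is independent of $s$.

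The equation now says that $f\pm i\eta(e)$ is a holomorphic function of $w\in\C^*$ for one choice of sign, and that $\eta-\eta(e)e^\flat=\re(g\,dz)$ with $g$ holomorphic. Both functions are $O(|\log|w||^{1/2})$ at $0$. At infinity they are $O(|w|^{1/2})$ and $O(|w|^{3/2})$. So the first is constant and $g=c_1+c_2w$.
\end{proof}

\subsection{Approximate Solutions}
Along $\Gamma$ we have $TY=\R e\oplus\ell_Y$ and $TW=\R e\oplus\ell_W$ for $I$-complex lines $\ell_Y,\ell_W$. They are distinct, because $X$ is tangent to $W$ but not to $Y$. Let $X^\perp$ be the component of $X$ in $\ell_W$, and let $\nu$ be the outward conormal of $\partial W$ of length $|X^\perp|$. Choose the sign of $e$ so that $I\nu=X^\perp$. Extend $\nu$ to a $G$-invariant vector field on $M$ that is tangent to $W$ near $\partial W$. An element $h\in H$ preserves $e$ and $I$ if $h_*X=X$, and reverses both if $h_*X=-X$.

An invariant tubular neighbourhood of $\Gamma$ gives a Hermitian line bundle on $Y$ with a section that vanishes exactly on $\Gamma$ and has an invertible, complex linear derivative on $\ell_Y$. The group $H$ acts on this bundle, linearly or antilinearly, and fixes the section. As $Y$ is a homotopy sphere, the bundle has flat unitary connections. Averaging gives an invariant one. In a parallel trivialisation the section is a function $P\colon Y\to\C$ with
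\[P\circ h=c_hP\quad\text{or}\quad P\circ h=c_h\bar P,\qquad |c_h|=1,\]
according to the sign of $h_*X=\pm X$. On $A$ the map $h\mapsto c_h$ is a character. We take $N$ in the residue class for which $c_h=e^{-iN\theta}$ whenever $h=e^{\theta X}\in A$.

Near $\Gamma$ use coordinates $(s,w)$ on $Y$, where $w=P$ and $s$ is arclength on $\Gamma$. Apply $e^{\theta X}$ and then the time $x$ flow of $\nu$. Modulo $A$ this gives coordinates $(s,z,w)$, with $z=x+i\theta$, on an embedded hypersurface, for $|x|,|w|\le2r_0$ and some $r_0>0$. In them,
\[S^1Y=\{x=0\},\qquad W=\{w=0,\ x\le0\}.\]
At points of $\partial W$ their differentials are linear coordinates as in Section \ref{sec:model}.

The approximate solution $L$ is given by
\begin{equation}\label{eq:approx}
w=\eps e^{Nz}\qquad\text{for } x\ge-r_0,\ |w|\le r_0 .
\end{equation}
For $-2r_0\le x\le-r_0$ we multiply the right-hand side by a cut-off function of $x$, and then continue by $W$. For $r_0\le|w|\le 2r_0$ we write \eqref{eq:approx} as $x=\eps\log(|w|/\eps)$, $N\theta=\arg w$. We multiply this $x$ by a cut-off function of $|w|$, and then continue by $\{e^{\theta X}y\mid N\theta=\arg P(y)\}$.

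By the choice of $N$, this defines a closed embedded submanifold. It has the topology described in Theorem \ref{thm:glue}. Its stabiliser $G_N\subset G$ is finite and contains every $e^{\theta X}h$ with $e^{iN\theta}=c_h$. So $G_N$ contains $\Z_N$ and meets each component of $G$.

Let $\rho$ be a smooth $G$-invariant function equal to $(\eps^2+\mathrm{dist}(\cdot,\partial W)^2)^{1/2}$ near $\partial W$ and uniformly smooth and positive elsewhere. Equation \eqref{eq:approx} is the model $\hat L$ scaled by $\eps$, and two facts can be read off from it.
\begin{itemize}
\item[(F1)] The intrinsic ball of radius $c\rho(q)$ about $q\in L$, rescaled to unit size, is a graph with uniform bounds on all derivatives.
\item[(F2)] If $p,q\in L$ are at a small distance $d$ in $M$, then some $\Z_N$-translate of $p$ is joined to $q$ by a path in $L$ of length at most $Cd$.
\end{itemize}
For (F2), note that $\hat L$ modulo its period is a Lipschitz graph over the $(s,z)$-coordinates where $|w|\le2$, and over the $(s,w)$-coordinates where $|w|\ge\frac12$.

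\begin{lma}\label{lma:error}
Let $\mathcal F$ be a smooth tensor-valued function of oriented three-planes that vanishes on special planes. Then $|\nabla^k\mathcal F(TL)|\le C_k\,\eps|\log\eps|\,\rho^{-k}$.
\end{lma}
\begin{proof}
In the cut-off regions $L$ is $O(\eps|\log\eps|)$-close to a Lagrangian with all derivatives, and beyond them it is Lagrangian. In the region \eqref{eq:approx} its tangent plane is spanned by $\partial_s$ and the line $dw=\sigma\,dz$, where $\sigma=Nw$. Regard $\mathcal F$ as a function of $(s,\theta,x,w,\sigma)$ with $\sigma\in\C\cup\{\infty\}$. It vanishes on
\[\{x=w=0\},\qquad\{x=0,\ \sigma=\infty\},\qquad\{w=0,\ \sigma=0,\ x\le0\}.\]
For $x\ge0$, Taylor's theorem writes $\mathcal F$ as a combination, with smooth coefficients, of $x$ and of products of a component of $w$ with a component of $1/\sigma$. On $L$ we have $x\le\eps|\log\eps|$ and $|w/\sigma|=\eps$.

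For $x\le0$ it is likewise a combination of the components of $w$ and $x\sigma$. On $L$ we have $|w|=\eps e^{Nx}$ and $|x\sigma|=|x|e^{Nx}$, and both are at most $\eps$. In either case the expressions keep these bounds, up to a constant, under $\rho^k\nabla^k$.
\end{proof}

In particular $\im\psi$ orients $L$. From now on $*$ and $D$ refer to this orientation and the induced metric.

\subsection{A Uniform Estimate}
Let $\cV=(V,f)$, with $V$ a section of $TM|_L$ and $f$ a function. Put $F_V=\exp V\colon L\to M$ and
\[\Phi(\cV)=\big(*F_V^*\omega+df,\ -*F_V^*\re\psi-f\big),\qquad \xi_\cV=(\iota_V\omega|_L,f).\]
We allow $V$ to have a tangential part, since we must translate the neck by more than its own size. We use the norms
\[\|E\|=\sup_q\rho^{1/2}\big(|E|+\rho^{1/2}[E]_{1/2}\big),\qquad\|\cV\|_1=\sup|\cV|+\|\nabla\cV\| ,\]
where $[E]_{1/2}$ is the H\"older seminorm on the ball in (F1).

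Let $\mathcal L$ be the linearisation of $\Phi$ at $0$. It is linear in $\cV$ and $\nabla\cV$, with coefficients that are smooth functions of $TL$. Hence $\|\mathcal L\cV\|\le C\|\cV\|_1$. By Cartan's formula,
\[\mathcal L\cV-D\xi_\cV=\big(3*\mathcal RV,\ -*d(\mathcal RV)\big),\qquad\mathcal RV=\iota_V\re\psi|_L-*\iota_V\omega|_L .\]
By \eqref{eq:star}, Lemma \ref{lma:error} applies to $\mathcal R$. Since $\rho\ge\eps$, we obtain
\begin{equation}\label{eq:small}
\|\Phi(0)\|\le C\eps|\log\eps|,\qquad\|\mathcal L\cV-D\xi_\cV\|\le C\eps^{1/2}|\log\eps|\,\|\cV\|_1 .
\end{equation}

\begin{prop}\label{prop:inverse}
For large $N$ there is a linear map $\mathcal P$, taking $G_N$-invariant pairs $E$ to $G_N$-invariant pairs $\cV$, with $D\xi_{\mathcal PE}=E$ and $\|\mathcal PE\|_1\le C\|E\|$.
\end{prop}
\begin{proof}
Choose $S^1$-invariant vector fields $Z_1,\dots,Z_5$ on $M$ that form a basis of $e^\perp$ along $\partial W$. For $v\in\R^6$ put $v'=\sum_{l\le5}v_lZ_l$ and $\xi_v=(\iota_{v'}\omega|_L,v_6)$. The formula for $\mathcal L-D$ gives
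\begin{equation}\label{eq:transl}
|D\xi_v|\le C|v|\,(1+\eps|\log\eps|/\rho).
\end{equation}
For $y\in\partial W$ put $d_y=\eps+\mathrm{dist}(\cdot,S^1y)$, and let $c_y\subset L$ be the curve $\{x=0,\ s=s(y)\}$. The map $v\mapsto\xi_v|_{c_y}$ is uniformly injective, because it is injective in the model. Given a $\Z_N$-invariant $\xi$, let $\xi_{v(y)}$ be its best approximation in $L^2(c_y)$, and define
\[\langle\xi\rangle=\sup_y|v(y)|+\sup_{y,q}\,d_y(q)^{-1/2}\,|\xi-\xi_{v(y)}|(q).\]
Comparing two approximations on $c_{y'}$ shows that
\begin{equation}\label{eq:holder}
|v(y)-v(y')|\le C\langle\xi\rangle\,d_y(y')^{1/2}.
\end{equation}
We claim that for large $N$ and $G_N$-invariant $\xi$,
\begin{equation}\label{eq:claim}
\langle\xi\rangle\le C\sup\rho^{1/2}|D\xi| .
\end{equation}
Suppose not. Then along a sequence $N\to\infty$ we have $\langle\xi_N\rangle=1$ and $\sup\rho^{1/2}|D\xi_N|\to0$. We pass to subsequences freely.

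\emph{Step 1: the unit scale.} By \eqref{eq:holder}, the functions $v_N$ converge uniformly to a continuous function $v$. Being $\Z_N$-invariant, $\xi_N$ defines a pair on any compact subset of $Y\setminus\Gamma$. Over compact subsets of $W\setminus\partial W$, the manifold $L$ is a graph that converges to $W$. By interior estimates, $\xi_N$ converges locally uniformly to an $H$-invariant pair $\xi_Y$ and a $G$-invariant pair $\xi_W$, both annihilated by $D$.

Since $\langle\xi_N\rangle=1$, these extend continuously to $\Gamma$ and $\partial W$. Their values there are the restrictions of $(\iota_{v'}\omega,v_6)$ to $TY$ and $TW$. In particular, $f$ and $\eta(e)$ have the same boundary values on the two sides.

A bounded solution of a first order linear system remains a weak solution across a submanifold of codimension two. So $D\xi_Y=0$ on $Y$, and $\xi_Y=0$ by \eqref{eq:f} and (N1). Thus $f_W$ and $\eta_W(e)$ vanish on $\partial W$. The maximum principle for \eqref{eq:f} gives $f_W=0$, and (N2) gives $\eta_W=0$. As $TY+TW=(Je)^\perp$ and $v'\perp e$, it follows that $v=0$. Near $\partial W$ we have $|\xi_N|\le C(\sup|v_N|+\rho^{1/2})$. Hence $\xi_N\to0$ uniformly.

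It follows that there are $y_N$ and $q_N$ such that $R_N=d_{y_N}(q_N)\to0$ and
\[\hat\xi_N=R_N^{-1/2}(\xi_N-\xi_{v_N(y_N)})\]
has norm at least $\frac12$ at $q_N$. Note that $|\hat\xi_N|\le(d_{y_N}/R_N)^{1/2}$. Rescale the coordinates about $y_N$ and the metric by $1/R_N$, keeping the components of $\hat\xi_N$ in orthonormal frames fixed. By \eqref{eq:transl}, the rescaled pairs satisfy $D_0\hat\xi_N\to0$ locally uniformly on the sets $\rho\ge cR_N$.

\emph{Step 2: $R_N/\eps$ is bounded.} Then $L$ converges to a dilate of $\hat L$, and $\hat\xi_N$ converges to a non-zero periodic solution. By Lemma \ref{lma:liouville} the limit is some $\xi_v$. But it is orthogonal to every $\xi_v$ on the curve $\{x=s=0\}$. This is a contradiction.

\emph{Step 3: $R_N/\eps\to\infty$.} We repeat Step 1 in the tangent space at $y=\lim y_N$. By \eqref{eq:holder}, the rescaled functions $R_N^{-1/2}(v_N-v_N(y_N))$ converge locally uniformly to a continuous function $\hat v$ on the line $\R e$. We obtain solutions $\hat\xi_Y$ on $T_yY\setminus\R e$ and $\hat\xi_W$ on the half-space $x<0$ in $T_yW$. Both are bounded by $C|q|^{1/2}$ at the point $q$, and both extend continuously with boundary values given by $\hat v$. The second is invariant under translation along $X$.

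The pair $\hat\xi_Y$ is harmonic on $T_yY$, so it is zero. Then $\hat f_W$ and $\hat\eta_W(e)$ are harmonic, vanish on the boundary and grow sublinearly. By reflection they are zero. Thus $\hat\eta_W$ is closed and coclosed, and $\partial_s\hat\eta_W=d(\hat\eta_W(e))=0$. So its coefficients depend only on $x$, which forces them to be constant and hence zero. As in Step 1, $\hat v=0$ and $\hat\xi_N\to0$ uniformly on the set $d_{y_N}\le R_N$. This contradicts the choice of $q_N$ and proves \eqref{eq:claim}.

\emph{Step 4: the lift.} By \eqref{eq:claim}, the self-adjoint operator $D$ is injective, and hence bijective, on invariant pairs. Let $\|E\|\le1$ and $\xi=D^{-1}E$, so that $\langle\xi\rangle\le C$. Near $\partial W$ define
\[\tilde v(q)=\int v\big(s(q)+\rho(q)t\big)\chi(t)\,dt,\]
where $\chi$ is a bump function of integral one. Cut $\tilde v$ off at a fixed distance from $\partial W$. By \eqref{eq:holder}, we have $|\nabla^k\tilde v|\le C\rho^{1/2-k}$ for $k=1,2$, and $|\tilde v(q)-v(s(q))|\le C\rho^{1/2}$ near $\partial W$.

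So $\cV_0=(\sum_{l\le5}\tilde v_lZ_l,\tilde v_6)$ has $\|\cV_0\|_1\le C$. The remainder $(\eta_1,f_1)=\xi-\xi_{\cV_0}$ is bounded by $C\rho^{1/2}$, and $\|D(\eta_1,f_1)\|\le C$ by \eqref{eq:small}. Schauder estimates on the balls of (F1) show that $\cV_1=(-J\eta_1^\sharp,f_1)$ has $\|\cV_1\|_1\le C$. Also $\xi_{\cV_0+\cV_1}=\xi$. Let $\mathcal PE$ be the average of $\cV_0+\cV_1$ over $G_N$.
\end{proof}

\subsection{Solving the Equation}
\begin{proof}[Proof of Theorem \ref{thm:glue}]
Write $\Phi=\Phi(0)+\mathcal L+Q$. Pointwise, $Q$ is a smooth function of $TL$, $V$ and $\nabla V$ that vanishes to second order at $V=\nabla V=0$. We have $|\nabla V|\le\eps^{-1/2}\|\cV\|_1$. While this bound is small,
\[\|Q(\cV)-Q(\cV')\|\le C\eps^{-1/2}(\|\cV\|_1+\|\cV'\|_1)\,\|\cV-\cV'\|_1 .\]
By \eqref{eq:small} and Proposition \ref{prop:inverse}, the map $E\mapsto E-\Phi(\mathcal PE)$ is then a contraction of a ball of radius $C\eps|\log\eps|$ in the space of invariant pairs. Its fixed point gives an invariant solution of $\Phi(V,f)=0$ with
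\[|V|+|\nabla V|\le C\eps^{1/2}|\log\eps| .\]
In particular $F_V$ is an immersion of class $C^{1,1/2}$. The identity $dF_V^*\omega=3F_V^*\re\psi$ holds weakly and gives $d^*df+3f=0$. So $f=0$ and $F_V$ is Lagrangian. Its cone is calibrated, so it is minimal, and it is smooth by Morrey's regularity theorem \cite{Mor}.

Suppose that $F_V(p)=F_V(q)$. Then $p$ and $q$ are close. Choose local coordinates on $M$ in which $X$ is a coordinate field, and write $F_V=\mathrm{id}+\tilde V$. The function $\tilde V$ is $\Z_N$-periodic and $|d\tilde V|=o(1)$. By (F2),
\[|p-q|=|\tilde V(p)-\tilde V(q)|\le o(1)\,|p-q| .\]
So $p=q$, and $L_N=F_V(L)$ is embedded and equivariantly diffeomorphic to $L$.
\end{proof}

\section{Solid Tori and a Hyperbolic Link}\label{sec:link}
Suppose that $\Sp(1)\times S^1$ acts on $M$ by automorphisms, and that $e^{\pi X}$ acts as $-1\in\Sp(1)$. Let $U$ be the vector field generated by $\qi$, and let $T^2$ be the torus generated by $X$ and $U$. We regard $S^2$ as the set of unit imaginary quaternions.

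\begin{dfn}\label{dfn:block}
A \emph{block} is a triple $(Y,\phi,W_\qi)$ with the following properties.
\begin{itemize}
\item[(B1)] $Y$ is a Lagrangian orbit of $\Sp(1)$, and $(\Sp(1)\times S^1)/\pm1$ acts freely on $S^1Y$. We identify $Y$ with $\Sp(1)$.
\item[(B2)] $\phi$ is an automorphism that commutes with $\Sp(1)$, with $\phi Y=Y$, $\phi_*X=-X$ and $\phi^2=-1$. Every even Jacobi form on $Y$ is left-invariant and satisfies $\phi^*\eta=-\eta$.
\item[(B3)] $W_\qi$ is an embedded $T^2$-invariant Lagrangian solid torus on which $S^1$ acts freely. The field $U$ rotates the disc $W_\qi/S^1$ with angular speed two. The orbits of $X+U$ on $\partial W_\qi$ are meridians.
\item[(B4)] The translates $W_u=bW_\qi$, where $u=b\qi\bar b\in S^2$, are pairwise disjoint, and $W_u\cap S^1Y=\partial W_u$. The interiors of $W_u$ and $\phi W_{u'}$ are disjoint for all $u,u'$. There are $v_\pm\in S^2$, at an angle $\delta\in(0,\frac\pi3]$, such that
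\[W_u\cap Y=\{b\mid bv_+\bar b=u\},\qquad\phi W_u\cap Y=\{b\mid bv_-\bar b=u\}.\]
\item[(B5)] For some $K\in\mathfrak{sp}(1)$ orthogonal to $\qi$, the function $\omega(K,X)$ does not vanish identically on any two-dimensional $T^2$-orbit in $W_\qi$.
\item[(B6)] $W_\qi$ has a $T^2$-invariant Jacobi form with $\eta(U)\neq0$ on the boundary.
\end{itemize}
\end{dfn}

Given a block, choose $n\ge5$ with $\pi/n<\delta<3\pi/n$. Put
\[u_l=e^{2l\pi\qk/n}\,\qi,\qquad u'_l=e^{(2l+1)\pi\qk/n}\,\qi,\qquad W=\bigcup_{l\in\Z/n}\big(W_{u_l}\cup\phi W_{u'_l}\big).\]
Let $G$ be generated by $S^1$, $\qi$ and $\phi\,e^{\pi\qk/2n}$. Its identity component is $S^1$, and it permutes the $2n$ solid tori transitively. The boundaries of $W_u$ and $\phi W_{u'}$ meet only if the angle between $u$ and $u'$ is $\delta$. The angles between the $u_l$ and the $u'_m$ are odd multiples of $\pi/n$. So the solid tori are disjoint, and $(Y,W)$ is a configuration with $A=\{\pm1\}$.

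\begin{lma}\label{lma:nondeg}
This configuration is non-degenerate.
\end{lma}
\begin{proof}
The group $H$ contains $-1$ and $\phi\,e^{\pi\qk/2n}$, so (N1) follows from (B2).

For (N2) it suffices to work on $W_\qi$, where $e$ is parallel to $U$. We use the Grad--Shafranov reduction. Let $\eta$ be an $S^1$-invariant Jacobi form. Put $h=\eta(X)$ and $\vartheta=X^\flat/|X|^2$. Write $\eta=h\vartheta+\eta'$, with $\eta'$ pulled back from the disc $B=W_\qi/S^1$. In terms of the Hodge star $\star$ of the quotient metric, the Jacobi equation splits as
\[\eta'=\frac{\star dh}{3|X|},\qquad d\eta'+h\,d\vartheta+\frac{3h}{|X|}\mathrm{vol}_B=0 .\]
So $h$ determines $\eta$. All coefficients are invariant under rotations of $B$. In geodesic polar coordinates, with radius $\varrho$, the Fourier coefficients of $h$ therefore satisfy
\[(f_1h_m')'+(f_2-m^2f_3)h_m=0 .\]
Here the $f_l$ are real and independent of $m$, and $f_1,f_3>0$ for $\varrho>0$. The solutions that are bounded at the centre are the multiples of one real solution $H_m\sim\varrho^{|m|}$. The condition $\eta(U)=0$ on the boundary becomes a Robin condition $h_m'=\gamma h_m$, with $\gamma$ independent of $m$.

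By (B6), $H_0$ violates this condition. The Jacobi form $\iota_K\omega$ of (B5) satisfies it, since $K$ and $U$ are tangent to the Lagrangian $Y$ and commute with $X$. Its function $\omega(K,X)$ has only the modes $\pm1$. So $H_1$ satisfies the Robin condition, and $H_1>0$ for $\varrho>0$. For $|m|\ge2$ we have
\[f_1(H_m'H_1-H_1'H_m)=(m^2-1)\int_0^\varrho f_3H_mH_1 .\]
Hence $H_m/H_1$ is increasing and the left-hand side stays positive. So $H_m$ violates the Robin condition.

Thus a form as in (N2) has only the modes $\pm1$. It is also invariant under $\qi\in G$, which rotates $B$ by $\pi$. So it is zero.
\end{proof}

We need the following theorem of Cremaschi and Rodr\'iguez-Migueles \cite[Theorem 1.2]{CR}. Let a link in an orientable circle bundle over a finite-area hyperbolic surface project injectively to a filling collection of closed geodesics. Then its complement is hyperbolic of finite volume. Here \emph{injectively} means that distinct components cover distinct geodesics, each once. \emph{Filling} means that the complementary regions are discs and once-punctured discs.

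\begin{lma}\label{lma:link}
The manifold $(Y\setminus\Gamma)/\pm1$ is hyperbolic of finite volume.
\end{lma}
\begin{proof}
Consider the circle bundle $Y/\pm1\to S^2$ given by $b\mapsto bv_+\bar b$. Half of the components of the link are the fibres over the $u_l$. Removing them leaves a circle bundle over the $n$-punctured sphere. Each remaining component maps bijectively to the circle $c_l$ of radius $\delta$ about $u'_l$. Moving $v_-$ so that $\delta$ stays in $(\pi/n,3\pi/n)$ is an isotopy of the link. So we may assume that $\delta<2\pi/n$.

The punctured sphere is the double of an $n$-gon with vertices $u_l$. Number its sides so that side $l$ contains $u'_l$. Then $c_l$ is the double of an arc from side $l-1$ to side $l+1$. Consecutive arcs cross once, and all other pairs are disjoint.

In a regular ideal hyperbolic $n$-gon, the common perpendiculars of the sides $l-1$ and $l+1$ form the same pattern. Indeed, consecutive ones have interlaced endpoints. Two that end on the same side are distinct because $n\ge5$, and so they are disjoint. The remaining pairs have endpoints that are not interlaced. No three of the arcs cross pairwise, so a diffeomorphism of polygons matches the two systems.

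After doubling, the $c_l$ are distinct closed geodesics of a finite-area hyperbolic metric. Their complement consists of two $n$-gons, $n$ quadrilaterals and $n$ once-punctured bigons. So the theorem above applies.
\end{proof}

\begin{prop}\label{prop:blocks}
If $M$ has a block, then it contains infinitely many compact embedded special Lagrangians that are diffeomorphic to pairwise incommensurable hyperbolic manifolds.
\end{prop}
\begin{proof}
By Lemma \ref{lma:nondeg}, Theorem \ref{thm:glue} gives $L_N$ for all large $N$ of one parity. It is connected, because $\arg P$ has degree one on a meridian of $\Gamma$. The quotient $L_N/\Z_N$ is a Dehn filling of $(Y\setminus\Gamma)/\pm1$.

By (B3), a meridian of $W_\qi$ runs once along a component of $\Gamma/\pm1$ while $\theta$ increases by $\pi$. Along the filling slope, $\arg P=N\theta$ therefore increases by $N\pi$. So replacing $N$ by $N+2$ adds a meridian of the link to the slope. By symmetry, the slopes tend to infinity on every cusp.

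By Lemma \ref{lma:link} and Thurston's Dehn surgery theorem \cite[Theorems 5.8.2 and 6.5.6]{Thu}, $L_N/\Z_N$ is hyperbolic for large $N$. Its volume tends to that of the link complement and is strictly smaller. Its cover $L_N$ is then hyperbolic too. The volumes in one commensurability class form a closed discrete set \cite{Bor}. So each class contains only finitely many of the $L_N/\Z_N$.
\end{proof}

\section{Constructing the Blocks}\label{sec:blocks}
\subsection{$\cp$ and $S^6$}
Both spaces have a cohomogeneity one action of $\Sp(1)\times\Sp(1)$. The principal part consists of the points $[t;a,b]$ with $0<t<1$ and $a,b\in\Sp(1)$, modulo simultaneous right multiplication by $e^{\theta\qi}$. The identifications are
\[[\sqrt t\,a:\sqrt{1-t}\,b]\in\cp=\mathbb P_\C(\HH^2),\qquad(\sqrt{1-t}\,b\qi\bar b,\ \sqrt t\,b\bar a)\in S^6\subset\im\HH\oplus\HH .\]
The group $\Sp(1)$ of Section \ref{sec:link} acts on $b$ from the left. The circle acts by $a\mapsto e^{\theta\qi}a$, and we put $\phi(a)=\qj a$.

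Define $a_l$ in the same way as $b_l$, and put $c_l=b_l-a_l$. For $\cp$, the Maurer--Cartan description in \cite[Section 1.1]{Asl} gives
\[\omega=-dt\wedge c_1-2t(1-t)\,c_{23}+(ta_2+(1-t)b_2)\wedge(ta_3+(1-t)b_3).\]
For $S^6$, we contract the position vector $(y,h)$ with $dy_{123}-\sum_{\rm cyc}dy_1\wedge(dh_{01}+dh_{23})$. After translating by $(a,b)^{-1}$ we have
\[dy=(d\sqrt{1-t},\,2\sqrt{1-t}\,b_3,\,-2\sqrt{1-t}\,b_2),\qquad dh=(d\sqrt t,\,\sqrt t\,c_1,\,\sqrt t\,c_2,\,\sqrt t\,c_3).\]
In both cases the result is
\begin{equation}\label{eq:omega}
\omega=-\lambda\,dt\wedge c_1+p\,a_{23}+q\,b_{23}+r\,(a_2\wedge b_3+b_2\wedge a_3),
\end{equation}
with the coefficients below. The last column is the zero of $q$.
\[\begin{array}{c|ccccc}
&\lambda&p&q&r&t_*\\\hline
\cp&1&-t(2-3t)&(1-t)(1-3t)&3t(1-t)&1/3\\
S^6&1/(2\sqrt{1-t})&-t\sqrt{1-t}&(4-9t)\sqrt{1-t}&3t\sqrt{1-t}&4/9
\end{array}\]

Put $a_*=e^{-\pi\qk/4}$ and $Y=\{[t_*;a_*,b]\}$. This is Lagrangian and satisfies (B1). In $\cp$ it is the Berger sphere of \cite{Asl}. In $S^6$ it is the link of the Lawson--Osserman cone \cite{LO,HL}. Since $\qj a_*=-a_*\qi$, the map $\phi$ acts on $Y$ by $b\mapsto b\qi$.

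Vary $Y$ by $t=t_*+\dot t$ and $a=a_*\exp(\dot a_2\qj+\dot a_3\qk)$. The associated one-form has components $(-\lambda\dot t,-r\dot a_3,r\dot a_2)$. Linearising \eqref{eq:omega} gives \eqref{eq:berger} with $\mu=2$ and $\kappa=-q'(t_*)/\lambda(t_*)$. This is $2$ for $\cp$ and $10$ for $S^6$. As $\phi$ reverses $b_2$ and $b_3$, Lemma \ref{lma:berger} gives (B2).

To find $W_\qi$, consider points $[t;e^{-\alpha\qk/2},e^{-\beta\qk/2}]$. There
\begin{equation}\label{eq:contr}
\iota_X\omega=-\lambda\cos\alpha\,dt+\sin\alpha\,(pa_3+rb_3),\qquad
\iota_U\omega=\lambda\cos\beta\,dt+\sin\beta\,(ra_3+qb_3),
\end{equation}
and $\omega(X,U)=0$. On a curve of such points, $a_3=-\frac12d\alpha$ and $b_3=-\frac12d\beta$. Its $T^2$-orbit is Lagrangian when both forms in \eqref{eq:contr} vanish on the curve. This is the system
\begin{equation}\label{eq:ode}
\frac{d\alpha}{d\tau}=\cK\cot\alpha+\cot\beta,\qquad\frac{d\beta}{d\tau}=\cM\cot\beta-\cot\alpha,
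\end{equation}
where $\cK=q/r$, $\cM=-p/r$ and $d\tau=2\lambda r\,dt/(r^2-pq)$. Explicitly,
\[\begin{array}{c|ccc}
&\cK&\cM&\tau\\\hline
\cp&(1-3t)/3t&(2-3t)/(3-3t)&3t\\
S^6&(4-9t)/3t&1/3&-\frac34\log(1-t)
\end{array}\]
In both cases $1+\cK\cM>0$.

Multiplying by $\sin\alpha\sin\beta$ turns \eqref{eq:ode} into a smooth vector field in $(\tau,\alpha,\beta)$. It vanishes on the line $\alpha=\beta=0$, with transverse eigenvalues $\pm\sqrt{1+\cK\cM}$. By the unstable manifold theorem, the zero at $t=t_1$ has a unique smooth unstable curve, which depends smoothly on $t_1$. At the zero it has slope $d\beta/d\alpha=\cM/(1+\sqrt{1+\cK\cM})$. It is invariant under $(\alpha,\beta)\mapsto(-\alpha,-\beta)$. So it is given by a smooth even function $t(\alpha)$ and a smooth odd function $\beta(\alpha)$. With $T=\tan\beta\cot\alpha$, these satisfy
\[\frac{d\tau}{d\alpha}=F_1=\frac{\tan\beta}{1+\cK T},\qquad\frac{d\beta}{d\alpha}=F_2=\frac{\cM-T}{1+\cK T}.\]

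\begin{lma}\label{lma:ode}
For some $t_1$, the solution exists on $[0,\frac\pi2]$, both $t$ and $\beta$ are strictly increasing, and
\[t(\tfrac\pi2)=t_*,\qquad\beta_*:=\beta(\tfrac\pi2)\le\tfrac\pi6,\qquad\partial_{t_1}t(\tfrac\pi2)\ne0 .\]
\end{lma}
\begin{proof}
For $\cp$, take
\[\cos\alpha=\sqrt3\,\cK,\qquad\cos\beta=\sqrt3\,\cM,\qquad \tfrac1{3+\sqrt3}=t_1\le t\le\tfrac13 .\]
Then $t\sin\alpha=(1-t)\sin\beta$, and \eqref{eq:ode} follows by differentiation. Here $\beta_*=\frac\pi6$. This solution sweeps out part of the homogeneous $S^1\times S^2$ of \cite{Asl}.

For $S^6$, let $t_1\in(0,1)$. Initially $0<T<\frac13$. This persists for $\alpha<\frac\pi2$, since at $T=\frac13$ we would have $F_2=0$ and $T$ decreasing. As $\cK>-\frac53$, we get $1+\cK T>\frac49$ and $0<F_2\le\frac13$. So the solution exists on $[0,\frac\pi2]$, with $\beta\le\alpha/3$.

For $t_1=t_*$ we have $t(\frac\pi2)>t_*$. On the other hand, as long as $t\le t_*$ we have $\cK\ge0$, and $\tau$ increases by at most
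\[\int_0^{\pi/2}\tan(\alpha/3)\,d\alpha=\tfrac34\log\tfrac{16}9<\tfrac34\log\tfrac95=\tau(t_*).\]
So $t(\frac\pi2)<t_*$ for small $t_1$. The intermediate value theorem gives $t_1$.

It remains to prove transversality. Along both solutions,
\[\cK\ge0,\quad\partial_\tau\cK\le0,\quad-\tfrac14\le\partial_\tau\cM\le0,\quad0\le F_2\le\cM,\quad F_1\le\tan\beta,\quad\beta\le\tfrac\pi6 .\]
Differentiating $F_1=(\cK\cot\alpha+\cot\beta)^{-1}$ and $F_2=(\cM\cot\beta-\cot\alpha)F_1$ gives
\begin{align*}
\partial_\tau F_1&=-\partial_\tau\cK\,F_1^2\cot\alpha\ge0,&\partial_\beta F_1&=F_1^2/\sin^2\beta\in(0,\tfrac43],\\
\partial_\tau F_2&=\partial_\tau\cM\,F_1\cot\beta-\partial_\tau\cK\,F_1F_2\cot\alpha\ge-\tfrac14,&\partial_\beta F_2&=-(\cM-F_2)F_1/\sin^2\beta\le0 .
\end{align*}
Let a dot denote $\partial_{t_1}$ at fixed $\alpha$. Then $\dot\tau(0)>0$ and $\dot\beta(0)=0$. While $\dot\tau>0$, the ratio $S=\dot\beta/\dot\tau$ satisfies
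\[S'=\partial_\tau F_2+(\partial_\beta F_2-\partial_\tau F_1)S-\partial_\beta F_1\,S^2 .\]
Where $S\le0$, this is at least $-\frac14-\frac43S^2$. Hence $S\ge-\frac{\sqrt3}4\tan(\alpha/\sqrt3)$, which is bounded on $[0,\frac\pi2]$. So $(\log\dot\tau)'=\partial_\tau F_1+S\,\partial_\beta F_1$ is bounded below, and $\dot\tau$ stays positive.
\end{proof}

\begin{prop}\label{prop:cp3}
Both $\cp$ and $S^6$ have a block.
\end{prop}
\begin{proof}
Let $W_\qi$ be the $T^2$-orbit of the curve in Lemma \ref{lma:ode}. It is parametrised by
\[(\zeta,\theta')\mapsto\big[t(\alpha);\ \exp(-\zeta/2),\ e^{\theta'\qi}\exp(-\beta(\alpha)\zeta/2\alpha)\big],\qquad\zeta\in\langle\qj,\qk\rangle,\quad\alpha=|\zeta|\le\tfrac\pi2 .\]
This is a smooth embedding, since $t$ and $\beta/\alpha$ are even in $\alpha$. The field $X+U$ rotates $\zeta$ with angular speed two, and $U=\partial_{\theta'}$. This gives (B3).

On the principal part, define $\alpha$ as the angle between $\bar a\qi a$ and $\qi$. Then $S^1Y=\{t=t_*,\ \alpha=\frac\pi2\}$. We have $\alpha<\frac\pi2$ in the interior of $W_u$, and $\alpha>\frac\pi2$ in the interior of $\phi W_{u'}$. At a point of $W_u$, the vector $\bar bub$ lies at the angle $\beta(\alpha)$ from $\qi$ in the direction of $\bar a\qi a$. So the point determines $u$. Setting $a=a_*$ gives (B4), with $v_\pm=\qi\cos\beta_*\pm\qj\sin\beta_*$ and $\delta=2\beta_*$.

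For $K=\qk$, \eqref{eq:contr} gives $\omega(X,K)=r\sin\alpha$ on the curve. This is (B5). Finally, varying $t_1$ gives a $T^2$-invariant Jacobi form $\eta$ on $W_\qi$. On the boundary $q=0$, so \eqref{eq:contr} gives $\eta(U)=-\lambda\cos\beta_*\,\dot t\neq0$. This is (B6).
\end{proof}

\subsection{The Flag Manifold}
Write points of $\F$ as cosets of $g\in\mathrm U(3)$, whose columns span the three lines. For $K\in\mathfrak u(3)$ put $K_{ab}=(g^{-1}Kg)_{ab}$. The nearly K\"ahler metric is $-\frac1{12}$ times the Killing form \cite{MS}. Thus
\[|K|^2=\sum|K_{ab}|^2,\qquad\omega(K,K')=\sum\im(\overline{K_{ab}}\,K'_{ab}),\]
with sums over $(a,b)=(1,2),(2,3),(3,1)$. Let $\Sp(1)=\SU(2)$ be the upper left block, with $\qi=\mathrm{diag}(i,-i)$ and $\qj$ the real rotation by $\frac\pi2$. Let $e^{\theta X}=\mathrm{diag}(1,1,e^{i\theta})$. We use the matrices
\[R_\gamma=\begin{pmatrix}1/\sqrt2&-1/\sqrt2&0\\\cos\gamma/\sqrt2&\cos\gamma/\sqrt2&-\sin\gamma\\\sin\gamma/\sqrt2&\sin\gamma/\sqrt2&\cos\gamma\end{pmatrix},\]
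and define $\gamma_*$ by $\cos\gamma_*=1/\sqrt3$.

\begin{prop}\label{prop:flag}
The flag manifold has a block.
\end{prop}
\begin{proof}
Let $Y$ be the $\SU(2)$-orbit of $R_{\gamma_*}$. Then $S^1Y$ is the set where all $|g_{3a}|^2=\frac13$, and $\mathrm U(2)$ acts freely and transitively on it. The columns of $R_{\gamma_*}$ are $(x_a,1/\sqrt3)$, where the $x_a\in\R^2$ have length $\sqrt{2/3}$ and mutual angles $\frac{2\pi}3$.

At this point $X_{ab}=i/3$. For $K=\qj$, the three entries $K_{ab}$ are equal and real, of modulus $1/\sqrt3$. For a unit $K\in\langle\qi,\qk\rangle$ they are imaginary, their sum is zero, and $|K|^2=\frac23$. So $Y$ is Lagrangian, which gives (B1). It is a Berger sphere with axis $\qj$, $A_1=1$ and $A_2^2=\frac23$. The Jacobi form $\iota_X\omega$ is a non-zero multiple of the left-invariant form dual to the axis. This fixes the sign in \eqref{eq:berger} and gives $(\kappa,\mu)=(0,3)$.

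Consider the map that takes $g$ to $\qj\bar g$ and then swaps the last two columns. It preserves the metric and $\omega$, commutes with $\SU(2)$, reverses $X$ and has square $-1$. It preserves $S^1Y$, so its composite $\phi$ with some element of $S^1$ preserves $Y$. By Lemma \ref{lma:berger}, the even Jacobi forms on $Y$ are the multiples of $\iota_X\omega$. This gives (B2).

Let $\hat W$ be the orbit of $R_0$ under the lower right $\SU(2)$. Its first two lines are $[\pm1:\zeta_2:\zeta_3]$, where $(\zeta_2,\zeta_3)\in S^3$ is the first column of the group element. At $R_0$, the diagonal generator has only the entry $K_{12}$, of modulus $\frac12$. A unit off-diagonal generator has only the entries $K_{23}$ and $K_{31}$, of modulus $1/\sqrt2$, and their contributions to $\omega$ cancel. So $\hat W$ is a Lagrangian Berger sphere with $A_1=\frac12$ and $A_2=1$. Put
\[W_\qi=\{|\zeta_2|^2\le\tfrac13\}=\{g_{13}=0,\ |g_{11}|=|g_{12}|,\ |g_{33}|^2\le\tfrac13\}.\]
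This is the $T^2$-orbit of the $R_\gamma$ with $\gamma_*\le\gamma\le\frac\pi2$. The weights of $X$ and $U$ on $(\zeta_2,\zeta_3)$ are $(0,1)$ and $(-2,-1)$. This gives (B3).

We have $|g_{32}|^2>\frac13$ in the interior of $W_u$, and $|g_{32}|^2<\frac13$ in the interior of $\phi W_{u'}$. On $W_u$, the projection of the third line to $\C^2$ determines $u$. An element $b\in Y$ lies in $W_\qi$ if and only if it takes the line of $x_3$ to the second axis. It lies in $\phi W_\qi$ if and only if it takes the line of $x_2$ to the first axis. The lines $x_3^\perp$ and $x_2$ meet at the angle $\frac\pi6$. So (B4) holds with $\delta=\frac\pi3$.

At $R=R_\gamma$ we have $X_{ab}=iR_{3a}R_{3b}$, and the entries of $K=\qj$ are the cofactors $R_{3c}$, up to a common sign. So $\omega(K,X)=\pm\frac32\sin^2\gamma\cos\gamma$. This gives (B5).

On $\hat W$ the pair $(\kappa,\mu)$ is $(4,\frac32)$ or $(-8,-\frac32)$. The elements of $\mathfrak{su}(3)$ orthogonal to the lower right $\mathfrak u(2)$ generate $\mathfrak{su}(3)$, so they are not all tangent to $\hat W$. They give Jacobi forms of degree $k=1$. By \eqref{eq:disp}, this forces $(\kappa,\mu)=(4,\frac32)$.

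Put $y=|\zeta_2|^2-|\zeta_3|^2$, so that $W_\qi=\{y\le-\frac13\}$. By \eqref{eq:system}, a function $\eta_1(y)$ gives a $T^2$-invariant Jacobi form, with $\eta_2=-\frac23e_3\eta_1$ and $\eta_3=\frac23e_2\eta_1$, provided that
\[\big((1-y^2)\eta_1'\big)'+\tfrac32\eta_1=0 .\]
Take the regular solution with $\eta_1(-1)=1$. The function $-y$ solves the same equation with $2$ in place of $\frac32$. By Sturm comparison $\eta_1>0$ on $[-1,0]$, and hence $\eta_1'<0$ there.

The field $e_1$ has weights $(1,1)$, and $\eta(e_1)=\eta_1$. The generator $Z$ of the diagonal left translations has weights $(1,-1)$, and $\eta(Z)=y\eta_1-\frac43(1-y^2)\eta_1'$. Since $-2U=3e_1+Z$,
\[-2\eta(U)=(3+y)\eta_1-\tfrac43(1-y^2)\eta_1'>0 .\]
This is (B6).
\end{proof}

We can now state the main result. In it, hyperbolic refers to the diffeomorphism type and not to the induced metric.

\begin{thm}\label{thm:main}
Let $M$ be $\cp$, $\F$ or $S^6$ with its homogeneous nearly K\"ahler structure. Then $M$ contains infinitely many compact embedded special Lagrangians that are diffeomorphic to pairwise incommensurable closed hyperbolic three-manifolds. Each has finite stabiliser in the automorphism group of $M$, and none is foliated by circles.
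\end{thm}
\begin{proof}
Combine Propositions \ref{prop:blocks}, \ref{prop:cp3} and \ref{prop:flag}. A closed hyperbolic three-manifold has no foliation by circles and no non-trivial circle action. So the identity component of the stabiliser fixes the Lagrangian $L$ pointwise. It then fixes $TL\oplus JTL$ and is trivial.
\end{proof}

Taking cones, and using that coassociative submanifolds are calibrated \cite{HL}, gives the following.

\begin{crl}
There are infinitely many coassociative, and hence area-minimising, cones in $\R^7$ that are smooth and embedded away from the vertex and whose links are pairwise incommensurable closed hyperbolic three-manifolds. The $G_2$-cones over $\cp$ and $\F$ also contain infinitely many such coassociative cones.
\end{crl}

\begin{thebibliography}{HPO}\small
\bibitem[Asl]{Asl} B. Aslan, \emph{Special Lagrangians in nearly K\"ahler $\cp$}, J. Geom. Phys. 184 (2023).
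\bibitem[Bor]{Bor} A. Borel, \emph{Commensurability classes and volumes of hyperbolic 3-manifolds}, Ann. Scuola Norm. Sup. Pisa 8 (1981).
\bibitem[CR]{CR} T. Cremaschi and J. A. Rodr\'iguez-Migueles, \emph{Hyperbolicity of link complements in Seifert-fibered spaces}, Algebr. Geom. Topol. 20 (2020); numbering as in arXiv:1812.00567.
\bibitem[EGH]{EGH} Y. Eliashberg, A. Givental and H. Hofer, \emph{Introduction to symplectic field theory}, Geom. Funct. Anal., Special Volume (2000).
\bibitem[HK]{HK} M. Haskins and N. Kapouleas, \emph{Special Lagrangian cones with higher genus links}, Invent. Math. 167 (2007).
\bibitem[HL]{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982).
\bibitem[HPO]{HPO} S. Heller, F. Pedit and C. Ouyang, \emph{Embedded special Legendrian surfaces in $\mathbb S^5$}, arXiv:2604.21521.
\bibitem[Kaw]{Kaw} K. Kawai, \emph{Deformations of homogeneous associative submanifolds in nearly parallel $G_2$-manifolds}, Asian J. Math. 21 (2017).
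\bibitem[Kon]{Kon} M. Konstantinov, \emph{Higher rank local systems in Lagrangian Floer theory}, preprint (2017).
\bibitem[LO]{LO} H. B. Lawson and R. Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. 139 (1977).
\bibitem[Lot1]{Lot1} J. D. Lotay, \emph{Calibrated submanifolds of $\R^7$ and $\R^8$ with symmetries}, Q. J. Math. 58 (2007).
\bibitem[Lot2]{Lot2} J. D. Lotay, \emph{Ruled Lagrangian submanifolds of the 6-sphere}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem[Lot3]{Lot3} J. D. Lotay, \emph{Stability of coassociative conical singularities}, Comm. Anal. Geom. 20 (2012).
\bibitem[LV]{LV} M. Liefsoens and J. Van der Veken, \emph{Curvature and Lagrangian submanifolds of the homogeneous nearly K\"ahler $\cp$}, arXiv:2601.18504.
\bibitem[Mor]{Mor} C. B. Morrey, \emph{Multiple Integrals in the Calculus of Variations}, Springer, 1966.
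\bibitem[MS]{MS} A. Moroianu and U. Semmelmann, \emph{The Hermitian Laplace operator on nearly K\"ahler manifolds}, Comm. Math. Phys. 294 (2010).
\bibitem[Sim]{Sim} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).
\bibitem[Sto1]{Sto1} R. Storm, \emph{Lagrangian submanifolds of the nearly K\"ahler full flag manifold $F_{1,2}(\C^3)$}, J. Geom. Phys. 158 (2020).
\bibitem[Sto2]{Sto2} R. Storm, \emph{A note on Lagrangian submanifolds of twistor spaces and their relation to superminimal surfaces}, Differential Geom. Appl. 73 (2020).
\bibitem[Thu]{Thu} W. P. Thurston, \emph{The Geometry and Topology of Three-Manifolds}, Princeton lecture notes, 1980.
\bibitem[Wal]{Wal} G. S. Walsh, \emph{Great circle links and virtually fibered knots}, Topology 44 (2005).
\end{thebibliography}
\end{document}
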